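\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{set}[thm]{Setting}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\def\bF{\mathbb F}\def\bN{\mathbb N}\def\bZ{\mathbb Z}\def\bR{\mathbb R}
\def\cO{\mathscr O}\def\cK{\mathscr K}\def\cF{\mathscr F}\def\cU{\mathscr U}\def\cM{\mathscr M}
\def\gp{\mathrm{gp}}\def\gr{\mathrm{gr}}\def\dlog{d\!\log}
\def\Spec{\operatorname{Spec}}\def\cor{\operatorname{cor}}
\def\KL{K^{\log}}\def\bRR{\overline R}\def\bM{\overline M}
\def\lra{\longrightarrow}\def\wt{\widetilde}
\begin{document}
\title{The norm residue isomorphism for $p$-adic vanishing cycles of log regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
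\maketitle

\section{Introduction}\label{s1}

Fix a prime number $p$. Let $X$ be a noetherian scheme, $U$ an open subscheme on which $p$ is invertible, and $Y$ the reduced subscheme underlying $X\otimes\bF_p$. The immersions
\[ Y\overset{i}{\lra}X\overset{\psi}{\longleftarrow}U \]
give rise to the \'etale sheaves of \emph{$p$-adic vanishing cycles} $M^q_n:=i^*R^q\psi_*\mu_{p^n}^{\otimes q}$. For regular $X$, Kummer theory identifies $M^1_n$ with $i^*\psi_*\cO_U^\times/p^n$, and one would like a presentation of this kind in every degree. Let $\cK^M_q$ be the quotient of $(i^*\psi_*\cO_U^\times)^{\otimes q}$ by the tensors having two entries with sum $0$ or $1$. Cup products of Kummer classes define the symbol map
\[ \varrho^q_n:\cK^M_q/p^n\lra M^q_n. \]

Its surjectivity is due to Bloch and Kato \cite{BK} for smooth schemes over a discrete valuation ring, and to Hyodo \cite{H} for semistable ones. Saito and Sato \cite[Theorem 1.1]{SS} extended it to regular schemes that are quasi-log smooth over a henselian discrete valuation ring containing a primitive $p$-th root of unity. For smooth schemes, L\"uders and Morrow \cite[Theorem 1.3]{LM} proved that the symbol map is bijective. For any regular scheme flat over $\bZ$, Bhatt and Mathew \cite{BM} identified the subsheaf generated by symbols of units of $X$ with a syntomic cohomology sheaf; this does not say whether all of $M^q_n$ consists of symbols.

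We prove bijectivity for all log regular schemes in the sense of Kato \cite{K2}, \cite{N}.

\begin{thm}\label{main}
Let $X$ be a log regular scheme and $U$ the open subscheme where its log structure is trivial. If $p$ is invertible on $U$, then $\varrho^q_n$ is an isomorphism for all $q\ge0$ and $n\ge1$.
\end{thm}

The theorem applies whenever $X$ is regular and $X\smallsetminus U$ is a normal crossing divisor containing $Y$, with arbitrary multiplicities. It also applies to every fine saturated log smooth scheme over a discrete valuation ring of mixed characteristic $(0,p)$ with its standard log structure. No root of unity is needed, and $X$ need not be excellent or of finite type over a base. Some condition on the special fibre is necessary: for regular $X$ with a cuspidal special fibre, $\varrho^2_1$ need not be surjective (Example \ref{cusp}).

Theorem \ref{main} is the strictly henselian case of a statement about rings. Let $R$ be a henselian log regular local ring and let $\Spec S\subset\Spec R$ be the locus where the log structure is trivial (see Setting \ref{set}). Let $\KL_*(R)$ be the tensor algebra of $S^\times$ modulo the relations
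\[ y\otimes(-y)\quad(y\in S^\times),\qquad a\otimes(1-a)\quad(a\in R\cap S^\times,\ 1-a\in R^\times). \]

\begin{thm}\label{local}
Assume that the residue field $\kappa$ of $R$ has characteristic $p$ and that $p\in S^\times$. Then the symbol map
\[ h^q_n:\KL_q(R)/p^n\lra H^q_{\text{\rm\'et}}(S,\mu_{p^n}^{\otimes q}) \]
is surjective for all $q$ and $n$. It is bijective if $\kappa$ is infinite.
\end{thm}

Injectivity can fail for $\kappa=\bF_2$ (Example \ref{F2}). We do not treat non-henselian local rings; in the smooth case, \cite{LM} needs $R$ to be henselian only along $p$.

We also determine the structure of $M^q_1$. For a rational number $t\ge0$, let $\cF^t\subset\cO_X$ be the ideal of functions whose order along each component of $Y$ is at least $t$ times that of $p$. Let $\omega^\bullet_Y$ be the absolute logarithmic de Rham complex of $Y$, and $\omega^q_{Y,\log}\subset\omega^q_Y$ the subsheaf generated by products of forms $\dlog y$. The sheaves $\omega^j_t:=\cF^t/\cF^{>t}\otimes\omega^j_Y$ form a complex (\S\ref{s2}). For $t>0$, let $\cU^t\subset M^q_1$ be generated by the symbols $\{1+a,y_2,\dots,y_q\}$ with $a\in\cF^t$.

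\begin{thm}\label{structure}
Under the assumptions of Theorem \ref{main} we have
\[ M^q_1/\cU^{>0}\cong\omega^q_{Y,\log},\qquad \cU^t/\cU^{>t}\cong d\omega^{q-1}_t\quad\Big(0<t<\frac p{p-1}\Big),\qquad \cU^{p/(p-1)}=0. \]
A section of $M^q_1$ that vanishes at the generic points of $Y$ is zero.
\end{thm}

The proof has three parts. Injectivity modulo $p$ is obtained in \S\S\ref{s2}--\ref{s4}. We use the symbol calculus of \cite{BK} and a variant of Kato's Cartier isomorphism from \cite[\S3]{SS}, with the filtration $\cF^t$ in place of the multi-index filtration used there. The main new point is a Bloch--Kato--Gabber theorem for the singular log scheme $Y$ (Theorem \ref{BKG}).

Surjectivity in the presence of a $p$-th root of unity is proved in \S\S\ref{s5}--\ref{s6}. A log blow-up reduces it to regular rings, in the spirit of \cite{H}, \cite{Ts} and \cite{SS}. We resolve a regular ring simplicially by log smooth ones, to which the theorem of Saito and Sato applies. Cohomology can be computed on this resolution thanks to the \'etale comparison theorem for syntomic cohomology \cite{BS}, \cite{BL}, \cite{BM}. The idea of reaching new rings by Kan extension comes from \cite{AMMN}, \cite{LM} and \cite{BM}.

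In \S\ref{s7} we remove the root of unity. No norm map on $\KL_q$ is available beforehand, so we present $R$ by rings with reduced special fibre, for which the descent can be done directly. Here and in \S\ref{s3} we use a logarithmic form of the right exactness of Milnor $K$-theory observed in \cite{LM}.

\medskip
All cohomology is \'etale. Monoids denoted by $P$, $Q$, $N$ are written additively, and $P^+:=P\smallsetminus\{0\}$. The following notation is in force from now on.

\begin{set}\label{set}
$R$ is a henselian noetherian local ring whose residue field $\kappa$ has characteristic $p$. $P$ is a sharp, fine and saturated monoid, and $\alpha:P\to(R,\times)$ is a homomorphism sending $P^+$ into the maximal ideal. We assume:
\begin{itemize}
\item $R/\alpha(P^+)R$ is regular of dimension $\dim R-\operatorname{rank}P^\gp$;
\item $p$ is invertible in $S:=R[\alpha(P)^{-1}]$.
\end{itemize}
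\end{set}

By \cite[(4.1), (11.6)]{K2}, $R$ is a normal domain, $M:=R\cap S^\times$ equals $R^\times\times P$, and $M^\gp=S^\times$. We write $p=u\,\alpha(m)$ with $u\in R^\times$ and $m\in P^+$. We put $t_0:=p/(p-1)$. The letter $\zeta$ denotes a primitive $p$-th root of unity, and $\lambda:=\zeta-1$.

\section{Graded differential modules and the Cartier isomorphism}\label{s2}

Let $W$ be a Cohen ring of $\kappa$. By \cite[(3.2)]{K2}, $\widehat R$ is the quotient of a ring $W[[P]][[z_1,\dots,z_d]]$ by one element with constant term $p$. If $\wt u$ lifts $u$, then $p-\wt u[m]$ is a multiple of that element and has the same constant term. Hence
\begin{equation}\label{complete}
\widehat R\cong W[[P]][[z_1,\dots,z_d]]/(p-\wt u[m]).
\end{equation}

\begin{lem}\label{tor}
If $E'\subset E$ are subsets of $P^\gp$ stable under translation by $P$, then $\operatorname{Tor}_j^{\bZ[P]}(R,\bZ[E]/\bZ[E'])=0$ for $j>0$.
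\end{lem}
\begin{proof}
We may assume that $E$ is finitely generated and that $R$ is complete. The module then has a finite filtration with quotients $\bZ[Q]$, where $Q$ is a face of $P$. The ring $W[[P]][[z]]$ is flat over $\bZ[P]$, and $p-\wt u[m]$ is non-zero in the domain $W[[Q]][[z]]$. The claim follows from \eqref{complete}.
\end{proof}

Let $P_\bR$ be the cone spanned by $P$. Let $v_1,\dots,v_s$ be the linear forms that define the facets of $P_\bR$ not containing $m$, normalized by $v_l(m)=1$. For $x\in P$ put $\deg x:=\min_l v_l(x)$.

\begin{defn}
For a rational number $t\ge0$ put
\[ J^t:=\{x\in P\mid\deg x\ge t\}=\{x\in P^\gp\mid x-tm\in P_\bR\}, \]
$M^t:=R^\times\alpha(J^t)$ and $F^t:=\alpha(J^t)R$. Define $J^{>t}$ and $F^{>t}$ similarly, and put
\[ \bRR:=R/F^{>0},\qquad\Theta:=\bF_p[P]/\bF_p[J^{>0}],\qquad G^t:=\bF_p[J^t]/\bF_p[J^{>t}]. \]
\end{defn}

The jumps of these filtrations have bounded denominators. We have $F^tF^{t'}\subset F^{t+t'}$ and $pF^t=F^{t+1}$. Since every element of $R$ is a sum of units, every element of $F^t$ is a sum of elements of $M^t$. An element $a\in M$ lies in $M^t$ if and only if $a^N\in p^{Nt}M$ for some $N\ge1$. So the filtration is independent of the chart, and it is compatible with localization and strict henselization. Lemma \ref{tor} gives
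\[ \gr^tR:=F^t/F^{>t}=G^t\otimes_\Theta\bRR. \]

\begin{lem}\label{pop}
$\bRR$ is a filtered colimit of smooth $\Theta$-algebras, and $\bRR=(R/p)_{\rm red}$.
\end{lem}
\begin{proof}
As $m\in J^{>0}$, the completion of $\bRR$ is $\kappa[[P]][[z]]/(J^{>0})$ by \eqref{complete}. This is a completed local ring of the excellent ring $\kappa\otimes\Theta[z]$, so the map from $\Theta$ to it is regular. By faithful flatness $\Theta\to\bRR$ is regular, and Popescu's theorem \cite[Tag 07GC]{St} applies. Since $\Theta$ is reduced, so is $\bRR$. Finally, $F^{>0}$ contains $p$ and is nilpotent modulo $p$.
\end{proof}

Give $\bRR$ the log structure $\bM:=\bRR^\times\times P$, and let $\omega^\bullet$ be its absolute logarithmic de Rham complex \cite[(1.7)]{K1}. By Lemma \ref{pop} there is an exact sequence of flat $\bRR$-modules
\begin{equation}\label{omega}
0\lra\bRR\otimes P^\gp\lra\omega^1\lra\Omega^1_{\bRR/\Theta}\lra0.
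\end{equation}
Let $C^{-1}:\omega^j\to\omega^j/d\omega^{j-1}$ be the usual inverse Cartier operator.

\begin{defn}
Put $\omega^j_t:=\gr^tR\otimes_{\bRR}\omega^j=G^t\otimes_\Theta\omega^j$. Define $d:\omega^j_t\to\omega^{j+1}_t$ by
\[ d([x]\otimes\eta):=[x]\otimes(\dlog x\wedge\eta+d\eta). \]
Let $Z^j_t$ and $B^j_t$ be the cocycles and coboundaries of $\omega^\bullet_t$. Define
\[ C^{-1}:\omega^j_t\lra Z^j_{pt}/B^j_{pt},\qquad[x]\otimes\eta\longmapsto[px]\otimes C^{-1}\eta. \]
Let $\nu^j$ and $\wt\nu^j$ be the kernel and cokernel of $1-C^{-1}:\omega^j\to\omega^j/B^j_0$.
\end{defn}

The group $\omega^j_t$ is generated by the forms $a\beta$ with $a\in M^t$ and $\beta=\dlog y_1\wedge\dots\wedge\dlog y_j$, $y_l\in M^\gp$. On these,
\[ d(a\beta)=a\,\dlog a\wedge\beta,\qquad C^{-1}(a\beta)=a^p\beta. \]
Thus both operators are independent of the chart, and they sheafify on $Y_{\text{\'et}}$. If $R$ is strictly henselian then $\wt\nu^j=0$, since Artin--Schreier equations are solvable in $\bRR$.

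\begin{thm}\label{cartier}
Let $t\ge0$.
\begin{enumerate}
\item[\rm(1)] $C^{-1}:\omega^j_t\to Z^j_{pt}/B^j_{pt}$ is bijective. This remains true with any filtered colimit of smooth $\Theta$-algebras in place of $\bRR$.
\item[\rm(2)] $\omega^j_t$ injects into the sum of its localizations at the minimal primes of $\bRR$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) We may replace $\bRR$ by an \'etale algebra over $\Theta[s_1^{\pm1},\dots,s_c^{\pm1}]$. The differential is linear over $p$-th powers, and the relative Frobenius of an \'etale map is an isomorphism. So we may replace it by $\Theta[s_1^{\pm1},\dots,s_c^{\pm1}]$ itself.

Put $\Gamma:=P^\gp\oplus\bZ^c$. Then $\omega^\bullet_{pt}$ is the direct sum of the complexes $\big(\bigwedge^\bullet(\Gamma/p),\,x\wedge-\big)$, over the $x\in P\oplus\bZ^c$ whose $P$-component has degree $pt$. Such a complex is exact if $x\notin p\Gamma$. If $x=px'$, its differential is zero, and $x'$ lies in $P\oplus\bZ^c$ because $P$ is saturated. The map $C^{-1}$ identifies the summand of $\omega^j_t$ indexed by $x'$ with the one indexed by $x$.

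(2) Let $G^t_l$ be the localization of $G^t$ along the facet $v_l=0$. It has the basis $\{x\in P^\gp\mid v_l(x)=t\}$, so it is free of rank at most $1$ over the corresponding localization of $\Theta$. The map $G^t\to\bigoplus_lG^t_l$ is injective. Tensoring with $\omega^j$, which is flat over $\Theta$ and over $\bRR$, embeds $\omega^j_t$ in a flat $\bRR$-module. As $\bRR$ is reduced, this proves (2).
\end{proof}

Part (2) for $j=0$ shows that $F^t$ agrees with the ideal $\cF^t$ of the introduction. Part (1) gives exact sequences
\begin{equation}\label{BZ}
0\to B^j_t\to Z^j_t\to\omega^j_{t/p}\to0,\qquad0\to Z^j_t\to\omega^j_t\to B^{j+1}_t\to0.
\end{equation}

\section{Milnor $K$-groups of the special fibre}\label{s3}

By a \emph{log local ring} we mean a local ring $A$ with a log structure $\alpha:M_A=A^\times\times N\to A$, where $N$ is sharp, fine and saturated and $\alpha(N^+)$ consists of non-units. Let $\KL_*(A)$ be the tensor algebra of $M_A^\gp$ modulo the relations
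\[ \{y,-y\}=0\quad(y\in M_A^\gp),\qquad\{a,1-\alpha(a)\}=0\quad(a\in M_A,\ 1-\alpha(a)\in A^\times). \]
This ring is graded commutative, and $\{y,y\}=\{y,-1\}$. It is functorial for local homomorphisms compatible with the log structures, and it commutes with filtered colimits. Put $k_q(A):=\KL_q(A)/p$.

\begin{lem}\label{quot}
Let $A\to A'$ be such a homomorphism, with $M_A\to M_{A'}$ surjective. Then $\KL_*(A')$ is the quotient of $\KL_*(A)$ by the ideal generated by the kernel of $M_A^\gp\to M_{A'}^\gp$.
\end{lem}
\begin{proof}
Every defining relation lifts, because the homomorphism is local.
\end{proof}

We need the Bloch--Kato--Gabber theorem in the following form. See \cite[Theorem 5.1]{Mo}, together with \cite[Proposition 10, Theorem 13]{Ke}.

\begin{fact}\label{classical}
For a regular local $\bF_p$-algebra $A$, the map
\[ \dlog:K^M_q(A)/p\lra\operatorname{Ker}\big(1-C^{-1}:\Omega^q_A\to\Omega^q_A/d\Omega^{q-1}_A\big) \]
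is surjective. It is bijective if the residue field of $A$ is infinite.
\end{fact}

\begin{thm}\label{BKG}
The map $\dlog:k_q(\bRR)\to\nu^q$ is surjective. It is bijective if $\kappa$ is infinite.
\end{thm}
\begin{proof}
Let $\kappa_0$ be the algebraic closure of $\bF_p$ in $\kappa$; it lifts to $\bRR$. By Lemma \ref{pop}, $\bRR$ is a filtered colimit of henselizations $A$ of smooth $\kappa_0\otimes\Theta$-algebras at primes containing $P^+$. If $\kappa$ is infinite, their residue fields are eventually infinite. So it suffices to treat such a ring $A$.

Choose units $s_1,\dots,s_c$ of $A$ that are \'etale coordinates over $\kappa_0\otimes\Theta$, and put $D:=A/\alpha(P^+)A$. This regular local ring is ind-\'etale over $\kappa_0[s_1^{\pm1},\dots,s_c^{\pm1}]$, so it lifts to $A$, and
\[ A=D\{P\}/(J^{>0}). \]
Here braces denote the henselization of a monoid algebra at the ideal generated by the maximal ideal of $D$ and the non-constant monomials. We shall compare $A$ with the \emph{free} log local rings $D\{X_1,\dots,X_r,T_1,\dots,T_l\}$, whose chart $\bN^r$ is generated by the $X_j$.

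Let $B$ be $A$ or a free ring, with chart $N$. The module $\omega^1_B$ is free on the $\dlog s_j$, the $\dlog$ of a basis of $N^\gp$, and the $dT_j$. Let $\phi$ be the endomorphism of the algebra $\omega^\bullet_B$ that is the $p$-th power map on $B$, fixes the logarithmic basis elements, and sends $dT_j$ to $T_j^{p-1}dT_j$. It lifts $C^{-1}$, so
\[ \nu^q_B=\{\eta\in\omega^q_B\mid\eta-\phi\eta\in d\omega^{q-1}_B\}. \]

\emph{Step 1. The assertion holds for free rings $B$.} We use induction on $r$; the case $r=0$ is Fact \ref{classical}. Put $X:=X_r$. Let $B'$ be the ring $B$ with $X$ removed from the chart, and let $B''\subset B$ be the free ring without the variable $X$. The decomposition $\omega^q_B=\omega^q_{B'}\oplus(\dlog X\wedge\omega^{q-1}_{B''})$ is compatible with $d$ and $\phi$. Thus $\nu^q_B=\nu^q_{B'}\oplus\nu^{q-1}_{B''}$, and it is enough to show that
\[ k_q(B')\oplus k_{q-1}(B'')\lra k_q(B),\qquad(z',z'')\longmapsto z'+\{X\}z'' \]
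is surjective.

We have $M_{B'}^\gp=M_{B''}^\gp\times(1+XB)$, and $\{X,X\}=\{X,-1\}=0$ in $k_2(B)$ because $-1=(-1)^p$. It remains to see that $\{X,1+Xb\}$ comes from $k_2(B')$ for $b\in B$. If $b$ is a unit, this symbol equals $-\{-b,1+Xb\}$. Otherwise $1+Xb=(1+X)(1+Xb')$, where $b'=(b-1)/(1+X)$ is a unit.

\emph{Step 2. A decomposition.} Let $\omega^\bullet_{B,+}$ be the ideal generated by the non-constant monomials and the $dT_j$. Then
\[ \omega^\bullet_B=\big(\Omega^\bullet_D\otimes{\textstyle\bigwedge^\bullet}N^\gp\big)\oplus\omega^\bullet_{B,+}, \]
and both summands are stable under $d$ and $\phi$. The map $1-\phi$ is bijective on $\omega^q_{B,+}$. Indeed, on the coefficient of a basis element containing $\bigwedge_{j\in I}dT_j$ it acts by $b\mapsto b-b^p\prod_{j\in I}T_j^{p-1}$. Here $b$ ranges over $B$ if $I\ne\emptyset$, and over the kernel of $B\to D$ if $I=\emptyset$. In both cases the map is bijective by Hensel's lemma. Applying $1-\phi$ on the second summand, we obtain
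\begin{equation}\label{nudec}
\nu^q_B\cong\Big(\bigoplus_j\nu^{q-j}_D\otimes{\textstyle\bigwedge^j}N^\gp\Big)\oplus d\omega^{q-1}_{B,+}.
\end{equation}

\emph{Step 3. A presentation of $A$.} Choose generators $x_1,\dots,x_r\in P^+$ of $P$. Choose finitely many pairs $(\beta_j,\beta'_j)$ of non-zero elements of $\bN^r$ generating the relations among them. Let the elements $\gamma_l\in\bN^r$ lift a finite set of generators of the ideal $J^{>0}$. Put
\[ A_0:=D\{X_1,\dots,X_r\},\qquad A_1:=D\{X_1,\dots,X_r,(X'_j)_j,(T_l)_l\}, \]
where the $X'_j$ belong to the chart and the $T_l$ do not. Define $\pi:A_0\to A$ by $X_j\mapsto\alpha(x_j)$, and define two $A_0$-algebra maps $\partial_0,\partial_1:A_1\to A_0$ by
\[ \partial_0X'_j=X^{\beta_j},\quad\partial_1X'_j=X^{\beta'_j},\qquad\partial_0T_l=0,\quad\partial_1T_l=X^{\gamma_l}. \]
These are maps of log local rings with $\pi\partial_0=\pi\partial_1$. They commute with $\phi$ and respect the decompositions of Step 2.

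Put $\partial:=\partial_1-\partial_0$. The image of $\partial:\omega^\bullet_{A_1}\to\omega^\bullet_{A_0}$ is an ideal. It contains $X^{\beta'_j}-X^{\beta_j}$, $X^{\gamma_l}$ and $\dlog X^{\beta'_j}-\dlog X^{\beta_j}$, which generate the kernel of $\pi$ on forms. Hence
\[ \omega^\bullet_{A_1}\overset\partial\lra\omega^\bullet_{A_0}\overset\pi\lra\omega^\bullet_A\lra0 \]
is exact. The corresponding sequence of exterior algebras of the groups $N^\gp$ is exact for the same reason.

The sequence of the groups $d\omega^{q-1}$ is also exact. Suppose that $\pi(d\xi)=0$. By Theorem \ref{cartier}\,(1), $\pi\xi=\phi\eta+d\eta'$ for some forms $\eta,\eta'$ on $A$, so $\pi\xi$ lifts to a closed form on $A_0$. After subtracting this lift we have $\pi\xi=0$. Then $\xi=\partial\xi_1$ for some $\xi_1$, and $d\xi=\partial(d\xi_1)$.

By \eqref{nudec}, the sequence $\nu^q_{A_1}\to\nu^q_{A_0}\to\nu^q_A\to0$ is therefore exact. The map $k_q(A_0)\to k_q(A)$ is surjective and kills $\partial k_q(A_1)$. The theorem now follows from Step 1 applied to $A_0$ and $A_1$.
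\end{proof}

\section{Structure of the unit filtration}\label{s4}

For $t>0$, let $U^t\subset k_q(R)$ be generated by the symbols $\{1+a,y_2,\dots,y_q\}$ with $a\in F^t$ and $y_j\in M^\gp$. (For $q=0$ put $U^t=0$.) By Lemma \ref{quot},
\begin{equation}\label{gr0}
k_q(R)/U^{>0}=k_q(\bRR).
\end{equation}

\begin{lem}\label{rho}
\begin{enumerate}
\item[\rm(1)] For $t>0$ there is a surjective homomorphism
\[ \rho_t:\omega^{q-1}_t/B^{q-1}_t\lra U^t/U^{>t} \]
sending $a\,\dlog y_2\wedge\dots\wedge\dlog y_q$ to $\{1+a,y_2,\dots,y_q\}$.
\item[\rm(2)] If $t<t_0$, then $\rho_t$ kills $Z^{q-1}_t$.
\item[\rm(3)] $U^{>t_0}=0$. If $R$ is strictly henselian, then $U^{t_0}=0$.
\item[\rm(4)] If $\zeta\in R$, then $\eta\mapsto\rho_{t_0}(\lambda^p\eta)$ induces a surjection $\wt\nu^{q-1}\to U^{t_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $(1+F^t)/(1+F^{>t})\cong\gr^tR$, symbols define a surjection $\gr^tR\otimes(M^\gp)^{\otimes(q-1)}\to U^t/U^{>t}$. For $a\in M^t$ and $b\in F^{>0}$, the relation $\{1-a(1-b),a(1-b)\}=0$ gives
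\[ \{1-a,1-b\}=-\Big\{1+\frac{ab}{1-a},\,a(1-b)\Big\}, \]
and $ab\in F^{>t}$. So the surjection depends only on the images of the $y_j$ in $\bM^\gp$. There $-1$ is a $p$-th power, so the surjection factors through $\gr^tR\otimes\bigwedge^{q-1}\bM^\gp$.

Every element of $\bRR$ is a sum of elements of $\alpha(\bM)$. By the universal property of $\omega^1$, it follows that $\omega^1$ is the quotient of $\bRR\otimes\bM^\gp$ by the submodule generated by the sums $\sum b_j\otimes b_j$ with $b_j\in M$ and $\sum b_j\in F^{>0}$. For such a sum and $a\in M^t$ we have $\{1+ab_j,-ab_j\}=0$, and so
\[ \sum_j\{1+ab_j,b_j\}=-\sum_j\{1+ab_j,-a\}=-\Big\{\prod_j(1+ab_j),-a\Big\}. \]
The product lies in $1+F^{>t}$. Thus the map factors through $\omega^{q-1}_t$. It kills $d(a\beta)=a\,\dlog a\wedge\beta$, because $\{1+a,a\}=\{1+a,-1\}$ lies in $U^{>t}$.

(2) For $a\in F^{t/p}$ we have $(1+a)^p\equiv1+a^p$ modulo $F^{1+t/p}$, and $1+t/p>t$. So $\rho_t$ kills the image of $C^{-1}$. Now apply Theorem \ref{cartier}\,(1).

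(3) Let $a\in F^{t_0}$. The equation $(1+az/p)^p=1+a$ follows from
\[ z+\sum_{j=2}^{p-1}\frac1p\binom pj\Big(\frac ap\Big)^{j-1}z^j+cz^p=1,\qquad c:=a^{p-1}/p^p\in R. \]
This equation reduces to $z+cz^p=1$ over $\kappa$. It has a simple root there if $a\in F^{>t_0}$, or if $\kappa$ is separably closed. In these cases $1+a$ is a $p$-th power by Hensel's lemma.

(4) Multiplication by $\lambda^p$ is an isomorphism of complexes $\omega^\bullet\cong\omega^\bullet_{t_0}$. For $a\in R$ we have $(1+\lambda a)^p\equiv1+\lambda^p(a^p-a)$ modulo $F^{>t_0}$. Now use (1) and (3).
\end{proof}

For a minimal prime $y$ of $\bRR$, let $K_y$ be the fraction field of the strict henselization of the discrete valuation ring $R_y$.

\begin{thm}\label{inj}
\begin{enumerate}
\item[\rm(1)] For $0<t<t_0$, $\rho_t$ induces an isomorphism
\[ B^q_t\cong\omega^{q-1}_t/Z^{q-1}_t\overset\sim\lra U^t/U^{>t}. \]
\item[\rm(2)] If $\kappa$ is infinite, then $k_q(R)/U^{>0}\cong\nu^q$, and the kernel of the map $k_q(R)\to\bigoplus_yH^q(K_y,\mu_p^{\otimes q})$ is $U^{t_0}$.
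\end{enumerate}
In particular, $h^q_1$ is injective if $R$ is strictly henselian.
\end{thm}
\begin{proof}
We first recall the case of $K_y$. Let $\pi$ be a prime element, $e$ the absolute ramification index and $L$ the residue field. For $t=l/e$ with $l\in\bN$ we have
\[ \omega^j_t=\pi^l\big(\Omega^j_L\oplus\Omega^{j-1}_L\wedge\dlog\pi\big). \]
Hence $\omega^{q-1}_t/Z^{q-1}_t$ is $\Omega^{q-1}_L$ if $p\nmid l$, and $d\Omega^{q-1}_L\oplus d\Omega^{q-2}_L$ if $p\mid l$. By \cite[\S\S4--5, cf.\ Corollary 1.4.1]{BK}, for $0<t<t_0$ the map $\rho_t$ identifies this group with the $t$-th graded quotient of $H^q(K_y,\mu_p^{\otimes q})$. By the same reference, $\dlog$ identifies the $0$-th graded quotient with $\Omega^q_{L,\log}\oplus\Omega^{q-1}_{L,\log}$.

Now let $0<t<t_0$ and $z\in U^t$, and write $z\equiv\rho_t(\eta)$ modulo $U^{>t}$. Suppose that for each $y$ the image of $z$ in $H^q(K_y,\mu_p^{\otimes q})$ lies in filtration $>t$. Then $d\eta$ vanishes at every $y$, so $d\eta=0$ by Theorem \ref{cartier}\,(2). This proves (1), and it shows that the kernel in (2) meets $U^{>0}$ in $U^{t_0}$.

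The isomorphism in (2) follows from \eqref{gr0} and Theorem \ref{BKG}. An element of the kernel has image zero in $\nu^q$, again by Theorem \ref{cartier}\,(2). So it lies in $U^{>0}$.
\end{proof}

\section{The symbol map when $R$ contains $\zeta$}\label{s5}

In this section we prove Theorem \ref{local} for $\zeta\in R$, admitting the following lemma. Its proof is given in \S\ref{s6}.

\begin{lem}\label{regular}
If $R$ is strictly henselian, $\zeta\in R$ and $P=\bN^r$, then $h^q_1$ is surjective for all $q$.
\end{lem}

Choose a regular subdivision $\Sigma$ of the cone dual to $P_\bR$. For $\sigma\in\Sigma$ put $P_\sigma:=\{x\in P^\gp\mid x\ge0\text{ on }\sigma\}$. The schemes $\Spec(R\otimes_{\bZ[P]}\bZ[P_\sigma])$ glue to a regular, log regular scheme $X'$. It is proper and log \'etale over $R$, and the locus where its log structure is trivial is $\Spec S$ \cite[\S10]{K2}. Let $Y'$ be the reduced special fibre of $X'$. We mark the sheaves of \S\ref{s2} on $Y'_{\text{\'et}}$ by a subscript $Y'$.

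\begin{lem}\label{blowup}
For all $j$ and $t\ge0$ we have $R\Gamma(Y',\omega^j_{t,Y'})=\omega^j_t$ and $R\Gamma(Y',B^j_{t,Y'})=B^j_t$. The cohomology of $\nu^j_{Y'}$ is $\nu^j$ in degree $0$, $\wt\nu^j$ in degree $1$, and zero in higher degrees.
\end{lem}
\begin{proof}
Put $J^t_\sigma:=\{x\in P^\gp\mid x-tm\ge0\text{ on }\sigma\}$. Consider the alternating \v Cech complex of the modules $\bZ[J^t_\sigma]$, augmented by $\bZ[J^t]$. It is graded by $P^\gp$. For $t=0$ it is exact, by the vanishing of the higher direct images of the structure sheaf under a toric modification \cite[(11.3)]{K2}. For general $t$, choose $N\geq1$ with $Nt\in\bZ$. The part of degree $x$ coincides with the part of degree $N(x-tm)$ of the complex for $t=0$. So the complex is exact for all $t$.

By Lemma \ref{tor} it stays exact after tensoring with $R$, and it then becomes the augmented \v Cech complex of $\cF^t$ on $X'$. Thus $R\Gamma(X',\cF^t)=F^t$, and hence $R\Gamma(Y',\cF^t/\cF^{>t})=\gr^tR$.

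Since $X'$ is log \'etale over $R$, the sheaf $\omega^j_{Y'}$ is the pull-back of the flat module $\omega^j$. This gives the first equality. The second follows from \eqref{BZ} by induction on $j$, starting from $B^0_t=0$. For the last assertion, use the exact sequence of \'etale sheaves $0\to\nu^j_{Y'}\to\omega^j_{Y'}\to\omega^j_{Y'}/B^j_{0,Y'}\to0$.
\end{proof}

The passage from $p$ to $p^n$ follows Tate's argument \cite{Ta}. Let
\[ \delta_n:H^{q-1}(S,\mu_p^{\otimes q})\lra H^q(S,\mu_{p^n}^{\otimes q}) \]
be the connecting map of $0\to\mu_{p^n}^{\otimes q}\to\mu_{p^{n+1}}^{\otimes q}\to\mu_p^{\otimes q}\to0$.

\begin{lem}\label{bockstein}
If $h^q_1$ is surjective, then so is every $h^q_n$. Suppose that $h^q_1$ is bijective, and that for all $n$ the image of $\delta_n$ consists of classes of $p$-torsion elements of $\KL_q(R)$. Then every $h^q_n$ is bijective.
\end{lem}
\begin{proof}
Surjectivity follows by induction from the long exact sequence. Suppose that $h^q_n$ is injective and $h^q_{n+1}(z)=0$. Then $z=pz'$, with $h^q_n(z')$ in the image of $\delta_n$. Hence $z'\equiv z''$ modulo $p^n$ for some $z''$ with $pz''=0$. So $z$ is divisible by $p^{n+1}$.
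\end{proof}

\begin{prop}\label{zeta}
Theorem \ref{local} holds if $\zeta\in R$.
\end{prop}
\begin{proof}
Identify $\mu_p$ with $\bZ/p$ by means of $\zeta$. Let $\cM^q$ be the sheaf $M^q_1$ of $X'$. Lemma \ref{regular} and Theorem \ref{inj} apply to the strictly henselian local rings of $X'$ at the points of $Y'$. They show that $\cM^q$ has a finite filtration with quotients $\nu^q_{Y'}$ and $B^q_{t,Y'}$ for $0<t<t_0$. By Lemma \ref{blowup}:
\begin{itemize}
\item $H^0(Y',\cM^q)$ has a filtration with quotients $\nu^q$ and $B^q_t$ for $0<t<t_0$;
\item $H^1(Y',\cM^q)=H^1(Y',\nu^q_{Y'})=\wt\nu^q$, and the higher cohomology vanishes.
\end{itemize}
The schemes $X'$ and $Y'$ are proper over the henselian ring $R$ and have the same reduced closed fibre. So proper base change gives a Leray spectral sequence $H^a(Y',\cM^b)\Rightarrow H^{a+b}(S,\bZ/p)$. It reduces to exact sequences
\begin{equation}\label{leray}
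0\lra\wt\nu^{q-1}\lra H^q(S,\bZ/p)\lra H^0(Y',\cM^q)\lra0.
\end{equation}

The map $k_q(R)/U^{t_0}\to H^0(Y',\cM^q)$ respects the filtrations. On the graded quotients it induces $\dlog:k_q(\bRR)\to\nu^q$ and the inverses of the $\rho_t$. By Theorems \ref{BKG} and \ref{inj}\,(1) it is surjective, and it is bijective if $\kappa$ is infinite.

It remains to treat $U^{t_0}$. For $a\in R$, the Kummer class of $1+\lambda^pa$ comes from the class $\chi_a\in H^1(R,\bZ/p)$ of the \'etale covering $((1+\lambda z)^p-1)/\lambda^p=a$. This covering reduces to $z^p-z=a$ over $\bRR$. The spectral sequence is compatible with the cup product by $\chi_a$. So the class of $\{1+\lambda^pa,y_2,\dots,y_q\}$ is the image of
\[ \chi_a\cup\beta\in H^1(Y',\nu^{q-1}_{Y'}),\qquad\beta=\dlog y_2\wedge\dots\wedge\dlog y_q. \]
Up to a universal sign, $\chi_a\cup\beta$ is the class of $a\beta$ in $\wt\nu^{q-1}$. Thus the surjection of Lemma \ref{rho}\,(4), followed by $h^q_1$, is the injection in \eqref{leray} up to sign. Hence $U^{t_0}$ maps isomorphically onto $\wt\nu^{q-1}$. This proves the case $n=1$.

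In particular, every element of $H^{q-1}(S,\mu_p^{\otimes q})$ has the form $\zeta\cup h^{q-1}_1(z)$. We have
\begin{equation}\label{deltazeta}
\delta_n\big(\zeta\cup h^{q-1}_1(z)\big)=\pm h^q_n(\{\zeta\}z),
\end{equation}
and $\{\zeta\}z$ is killed by $p$. So Lemma \ref{bockstein} applies.
\end{proof}

\section{Proof of Lemma \ref{regular}}\label{s6}

We call an augmented simplicial ring or abelian group a \emph{resolution} if its augmented chain complex is exact. We write $|-|$ for the colimit of a simplicial object in the derived $\infty$-category.

\begin{fact}\label{sifted}
Let $A_\bullet\to A$ be a resolution of rings, with $A$ and all $A_n$ henselian along $p$. Then for every $q$,
\[ \big|R\Gamma(A_\bullet[1/p],\mu_p^{\otimes q})\big|\overset\sim\lra R\Gamma(A[1/p],\mu_p^{\otimes q}). \]
\end{fact}

This combines three known properties of the syntomic complexes $\bF_p(j)$. First, by \cite[Theorem 5.1]{BM} (see also \cite[\S8.5]{BL}), $R\Gamma(A[1/p],\mu_p^{\otimes q})$ is naturally the colimit of
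\[ \bF_p(q)(A)\overset{v_1}\lra\bF_p(q+p-1)(A)\overset{v_1}\lra\cdots. \]
Second, if $A$ is henselian along $p$, then $\bF_p(j)(A)$ is the syntomic complex of the $p$-adic completion of $A$ \cite[\S8.4]{BL}. Third, the syntomic complex of the $p$-adic completion commutes with sifted colimits of animated rings \cite[Theorem 5.1\,(2)]{AMMN}, \cite[\S7.4]{BL}.

\begin{proof}[Proof of Lemma \ref{regular}]
The ring $R$ is regular. The images $\pi_1,\dots,\pi_r$ of the basis of $P$ are part of a regular system of parameters.

\emph{Step 1. Reduction to the case where every $\pi_j$ divides $p$.} Suppose that $\pi_r$ does not divide $p$. Put $S_1:=R[(\pi_1\cdots\pi_{r-1})^{-1}]$ and $S_2:=S_1/\pi_r$. Both $R$ and $R/\pi_r$ satisfy Setting \ref{set} with the chart $\bN^{r-1}$. Purity \cite{Fu} gives an exact sequence
\[ H^q(S_1,\mu_p^{\otimes q})\lra H^q(S,\mu_p^{\otimes q})\lra H^{q-1}(S_2,\mu_p^{\otimes(q-1)}). \]
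For $y_j\in S_1^\times$, the second map sends $\{\pi_r,y_2,\dots,y_q\}$ to $\pm\{y_2,\dots,y_q\}$. The map $S_1^\times\to S_2^\times$ is surjective. So we may conclude by induction on the number of $\pi_j$ that do not divide $p$.

From now on $S=R[1/p]$ and $\lambda=w\pi_1^{e_1}\cdots\pi_r^{e_r}$, with $w\in R^\times$ and all $e_j\ge1$.

\emph{Step 2. A resolution by log smooth rings.} Let $O$ be the henselization of $\bZ_{(p)}[\zeta]$. Then $R$ is an algebra over
\[ \Lambda:=O[T_1,\dots,T_r,T_0^{\pm1}]/(T_0T_1^{e_1}\cdots T_r^{e_r}-\lambda) \]
by $T_0\mapsto w$ and $T_j\mapsto\pi_j$. Since $T_0$ has exponent $1$, every polynomial ring in finitely many variables over $\Lambda$ is regular and log smooth over $O$. In particular it is quasi-log smooth in the sense of \cite{SS}, with empty horizontal divisor. By \cite[Theorem 1.1]{SS}, $h^q_1$ is surjective for its strict henselizations at points of the special fibre.

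Consider the forgetful functor from henselian local $\Lambda$-algebras with a local map to $R$, to sets over $R$. Its left adjoint sends $E\to R$ to the henselization of $\Lambda[X_e\mid e\in E]$ at the preimage of the maximal ideal of $R$. The associated comonad gives an augmented simplicial $\Lambda$-algebra $A_\bullet\to R$. It is a resolution, because the underlying augmented simplicial set has an extra degeneracy.

Each $A_n$ surjects onto $R$, so it is strictly henselian. It is a filtered colimit of strict henselizations as in the first paragraph, all with the chart $\bN^r$ given by $T_1,\dots,T_r$. The results of \S\S\ref{s2}--\ref{s4} pass to such colimits. Together with the surjectivity just quoted, Theorem \ref{inj} gives
\begin{equation}\label{terms}
k_q(A_n)\cong H^q(A_n[1/p],\bZ/p)\qquad\text{for all }q\text{ and }n.
\end{equation}

\emph{Step 3. $k_q(A_\bullet)\to k_q(R)$ is a resolution.} The element $T_1\cdots T_r$ is a non-zero-divisor in $R$ and in each $A_n$. Dividing by it, we get a resolution $\overline A_\bullet\to\bRR$ of $\Theta$-algebras. By Lemma \ref{pop}, all of these rings, including $\bRR$, are filtered colimits of smooth $\Theta$-algebras. On such algebras $\Omega^j_{-/\Theta}$ agrees with the $j$-th derived exterior power of the cotangent complex. Therefore $\Omega^j_{\overline A_\bullet/\Theta}\to\Omega^j_{\bRR/\Theta}$ is a resolution.

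By \eqref{omega}, $\omega^j(A_\bullet)\to\omega^j(R)$ is a resolution as well. Its terms are flat over $\Theta$, so the same holds for $\omega^j_t=G^t\otimes_\Theta\omega^j$. By \eqref{BZ} and induction on $j$, it holds for $Z^j_t$ and $B^j_t$. It then holds for $\nu^j$, since $\wt\nu^j=0$ for all the rings involved. By Theorem \ref{inj} and Lemma \ref{rho}\,(3), $k_q$ has a natural finite filtration with quotients $\nu^q$ and $B^q_t$, both for $R$ and for the $A_n$. This proves the claim.

\emph{Step 4. Conclusion.} Put $E_n:=R\Gamma(A_n[1/p],\bZ/p)$. By Fact \ref{sifted},
\[ R\Gamma(S,\bZ/p)=|E_\bullet|=\varinjlim_b\,|\tau_{\le b}E_\bullet|. \]
By \eqref{terms} and Step 3, the cone of $|\tau_{\le b-1}E_\bullet|\to|\tau_{\le b}E_\bullet|$ is $k_b(R)[-b]$. Hence $H^q(S,\bZ/p)\cong k_q(R)$, in such a way that $H^q(E_0)\to H^q(S,\bZ/p)$ becomes the surjection $k_q(A_0)\to k_q(R)$. So every class on $S$ comes from $A_0[1/p]$, where it is a sum of symbols.
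\end{proof}

\section{Descent, and proof of the main theorems}\label{s7}

Proposition \ref{zeta} covers the case $p=2$, so we assume that $p$ is odd. We begin with a case in which adjoining $\zeta$ preserves log regularity; compare \cite[\S1.2]{LM} for smooth algebras.

\begin{prop}\label{reduced}
Theorem \ref{local} holds if $P=Q\oplus\bN$ and $\alpha(0,1)=p$.
\end{prop}
\begin{proof}
The ring $R':=R\otimes_\bZ\bZ[\zeta]$ satisfies Setting \ref{set} with the chart $Q\oplus\bN$, $(0,1)\mapsto\lambda$. We have $R'/\lambda=R/p$, and $S'$ is Galois of degree $p-1$ over $S$. So on cohomology with $p$-primary coefficients, restriction is injective and the corestriction $\cor$ is surjective.

Modulo $p$-th powers, $S'^\times$ is generated by $S^\times$ and $1+\lambda R'$. Applying Lemma \ref{rho} to $R'$, we find for $j\ge1$ that
\begin{equation}\label{generation}
k_j(R')=k_j(R)+\{R'^\times\}\cdot k_{j-1}(R),
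\end{equation}
where the groups on the right stand for their images. By Proposition \ref{zeta} for $R'$ and the projection formula, $h^q_1$ is surjective for $R$. By Lemma \ref{bockstein}, so is every $h^q_n$.

Let $\kappa$ be infinite. The filtration $F^t$ of $R$ jumps only at integers, and $t_0$ is not an integer. So $U^{t_0}=U^{>t_0}=0$, and $h^q_1$ is injective by Theorem \ref{inj}\,(2).

It remains to check the condition on $\delta_n$ in Lemma \ref{bockstein}. By \eqref{deltazeta} for $R'$, the image of $\delta_n$ consists of the classes $\cor h^q_n(\{\zeta\}z)$ with $z\in k_{q-1}(R')$. If $z$ comes from $R$, this class is zero, because $\zeta$ has norm $1$. By \eqref{generation} and the projection formula, it suffices to represent $\cor h^2_n\{\zeta,w\}$ by a $p$-torsion element of $\KL_2(R)$, for each $w\in R'^\times$.

As $\kappa$ is infinite, Quillen's group $K_2(R)$ equals $K^M_2(R)$ \cite{vdK}, so it maps to $\KL_2(R)$. Let $\xi\in K_2(R)$ be the transfer of $\{\zeta,w\}$ along the finite free extension $R'/R$. Then $p\xi=0$, and the image of $\xi$ in $K_2(S')$ is the sum of the Galois conjugates of $\{\zeta,w\}$. The Chern class $c_{2,2}:K_2(S')\to H^2(S',\mu_{p^n}^{\otimes2})$ is a natural homomorphism that equals $-h^2_n$ on symbols \cite{So}. Therefore $h^2_n(\xi)$ and $\cor h^2_n\{\zeta,w\}$ have the same restriction to $S'$, and so they are equal.
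\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $V$ be the henselian discrete valuation ring, ind-\'etale over $\bZ_{(p)}$, whose residue field is the algebraic closure of $\bF_p$ in $\kappa$. It maps to $R$. Put $\Delta:=\mu_{p-1}(V)$.

\emph{Step 1. A presentation of $R$.} Let $B_0$ be the henselization of $V[P][X_a\mid a\in R]$ at the preimage of the maximal ideal of $R$ under $X_a\mapsto a$. Let $I$ be the kernel of the surjection $B_0\to R$. Let $B_1$ be the henselization of $B_0[T_f\mid f\in I]$ at the ideal generated by the maximal ideal of $B_0$ and the $T_f$. Define $B_0$-algebra maps $\partial_0,\partial_1:B_1\to B_0$ by $\partial_0T_f=0$ and $\partial_1T_f=f$.

Give $B_0$ and $B_1$ the chart $P\oplus\bN$ with $(0,1)\mapsto p$. They are filtered colimits of rings as in Proposition \ref{reduced}. If $\kappa$ is infinite, these rings eventually have infinite residue fields, by the choice of $V$. So Theorem \ref{local} holds for $B_0$ and $B_1$. The map $B_0\to R$ is compatible with the log structures and is surjective on them. The kernel of $M_{B_0}^\gp\to M^\gp$ is generated by $1+I$ and
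\[ \varepsilon:=-p/(X_{-u}[m]). \]

\emph{Step 2. A tame covering.} Make $B_0$, and hence $B_1$ and $R$, an algebra over $\bZ[P\oplus\bZ]$ by sending the generator of $\bZ$ to $X_{-u}$. Let $P^\sharp$ be the set of points of the lattice
\[ (P^\gp\oplus\bZ)+\bZ\cdot\frac{(m,1)}{p-1} \]
that lie in $P_\bR\times\bR$. For $B=B_0,B_1,R$ put
\[ B^\sharp:=B\otimes_{\bZ[P\oplus\bZ]}\bZ[P^\sharp]. \]
This algebra is finite and log \'etale over $B$. It is graded by $\bZ/(p-1)$, so $\Delta$ acts on it. After inverting $P$, it is the $\Delta$-torsor obtained by adjoining a $(p-1)$-th root of $X_{-u}[m]$.

The ring $B^\sharp$ is a finite product of henselian local rings, and the maps of Step 1 induce bijections between the factors. We define $\KL_q(B^\sharp)$ factor by factor. Log \'etale maps preserve log regularity \cite[(8.2)]{K2}. So each factor of $R^\sharp$ satisfies Setting \ref{set}. It contains a $(p-1)$-th root of $-p$, and hence contains $\zeta$. Each factor of $B_0^\sharp$ or $B_1^\sharp$ is again a filtered colimit of rings as in Proposition \ref{reduced}, with chart $(P^\sharp/\text{units})\oplus\bN$. Thus Theorem \ref{local} holds for $R^\sharp$, $B_0^\sharp$ and $B_1^\sharp$.

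\emph{Step 3. Taking invariants.} For each of these six rings $B$, write $\mathbf H^q(B)$ for $H^q(-,\mu_{p^n}^{\otimes q})$ of the locus where its log structure is trivial. Since $\Delta$ has order prime to $p$, taking $\Delta$-invariants is exact on $\bZ/p^n[\Delta]$-modules, and $\mathbf H^q(B)=\mathbf H^q(B^\sharp)^\Delta$ for $B=B_0,B_1,R$.

The map $\KL_q(B_0^\sharp)\to\KL_q(R^\sharp)$ is surjective, so $\mathbf H^q(B_0^\sharp)\to\mathbf H^q(R^\sharp)$ is surjective. Hence so is $\mathbf H^q(B_0)\to\mathbf H^q(R)$. As $\mathbf H^q(B_0)$ is generated by symbols, $h^q_n$ is surjective for $R$.

Now let $\kappa$ be infinite. We claim that the sequence
\begin{equation}\label{present}
\KL_q(B_1)\oplus\KL_{q-1}(B_0)\xrightarrow{\ (\partial_1-\partial_0,\ \{\varepsilon\}\cdot)\ }\KL_q(B_0)\lra\KL_q(R)\lra0
\end{equation}
is exact. This follows from Lemma \ref{quot} and the identity
\[ \Big\{1+\sum c_jf_j,\,y_2,\dots,y_q\Big\}=(\partial_1-\partial_0)\Big\{1+\sum c_jT_{f_j},\,y_2,\dots,y_q\Big\} \]
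for $f_j\in I$ and $c_j\in B_0$. The same argument, with $c_j\in B_0^\sharp$, gives a $\Delta$-equivariant exact sequence of the same shape for $B_1^\sharp$, $B_0^\sharp$ and $R^\sharp$.

For $l=0,1$ and all $j$ we have
\[ \KL_j(B_l)/p^n=\mathbf H^j(B_l)=\mathbf H^j(B_l^\sharp)^\Delta=\big(\KL_j(B_l^\sharp)/p^n\big)^\Delta. \]
Compare \eqref{present} modulo $p^n$ with the invariants of the second sequence modulo $p^n$. We obtain
\[ \KL_q(R)/p^n\overset\sim\lra\big(\KL_q(R^\sharp)/p^n\big)^\Delta=\mathbf H^q(R^\sharp)^\Delta=\mathbf H^q(R).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{structure}]
The strict henselization $R$ of $X$ at a point of $Y$ satisfies Setting \ref{set}, and its residue field is infinite. The map $h^q_n$ factors as a surjection from $\KL_q(R)/p^n$ onto the stalk of $\cK^M_q/p^n$, followed by $\varrho^q_n$. Since $h^q_n$ is bijective, so are both factors. This proves Theorem \ref{main}.

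Theorem \ref{structure} now follows on stalks from Theorem \ref{inj} and Lemma \ref{rho}\,(3). The sheaf $\nu^q$ equals $\omega^q_{Y,\log}$ by Theorem \ref{BKG}.
\end{proof}

We end with the two examples announced in the introduction.

\begin{exmp}\label{cusp}
Let $X=\Spec\bZ_p[x,y]/(y^2-x^3-p)$, a regular scheme, and let $U=X[1/p]$. (For $p=3$, Feld \cite{Fe} uses this singularity to disprove Gersten injectivity with finite coefficients.) We show that $\varrho^2_1$ is not surjective.

Let $A$ be the strict henselization of $X$ at the cusp. Then $A/p$ is a domain. Its normalization $\wt A$ is a discrete valuation ring with prime element $\tau=y/x$, and $A/p=\overline\bF_p+\tau^2\wt A$. Let $L$ be its fraction field. Since $A[1/p]^\times=A^\times p^\bZ$, the tame symbol at $(p)$ of any symbol lies in $(A/p)^\times$.

In the localization sequence $K_2(A[1/p])\to G_1(A/p)\to K_1(A)$, the second map is zero, because $K_1(A)=A^\times$ injects into $K_1(A[1/p])$. The unit $1+\tau$ of $\wt A$ defines a class in $G_1(A/p)$. So there is an element $z\in K_2(A[1/p])$ with tame symbol $1+\tau$.

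Over the henselian valued field at $(p)$ we have $H^2(-,\mu_p^{\otimes2})=K_2/p$ by \cite[Theorem 5.12]{BK}. If $c_{2,2}(z)$ were a sum of symbols, we would therefore have $1+\tau\in(A/p)^\times L^{\times p}$. This is impossible, since $\dlog$ maps that group into $\tau\wt A\,d\tau$.
\end{exmp}

\begin{exmp}\label{F2}
Let $p=2$, $R=\bZ_2[[s]]$ and $P=\bN$ with $\alpha(1)=2$, so that $\bRR=\bF_2[[s]]$. No two units of $R$ have sum $1$. So sending $2$ to $1$ and reducing units modulo $2$ defines a homomorphism $k_2(R)/U^{>0}\to\bigwedge^2(\bRR^\times/2)$. It is non-zero on $z=\{1+s,1+s^3\}$.

On the other hand $\dlog z=0$, as $\Omega^2_{\bRR}=0$. The proof of Proposition \ref{zeta} shows that $h^2_1(z)\in h^2_1(U^{>0})$. Hence $h^2_1$ is not injective.
\end{exmp}

\begin{thebibliography}{AMMN}
\bibitem[AMMN]{AMMN} B. Antieau, A. Mathew, M. Morrow, T. Nikolaus, On the Beilinson fiber square, Duke Math. J. 171 (2022).
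\bibitem[BL]{BL} B. Bhatt, J. Lurie, Absolute prismatic cohomology, arXiv:2201.06120.
\bibitem[BM]{BM} B. Bhatt, A. Mathew, Syntomic complexes and $p$-adic \'etale Tate twists, Forum Math. Pi 11 (2023); arXiv:2202.04818.
\bibitem[BS]{BS} B. Bhatt, P. Scholze, Prisms and prismatic cohomology, Ann. of Math. 196 (2022).
\bibitem[BK]{BK} S. Bloch, K. Kato, $p$-adic \'etale cohomology, Publ. Math. IH\'ES 63 (1986), 107--152.
\bibitem[Fe]{Fe} N. Feld, Finite-coefficient Gersten injectivity fails in ramified mixed characteristic, arXiv:2608.05005.
\bibitem[Fu]{Fu} K. Fujiwara, A proof of the absolute purity conjecture (after Gabber), Adv. Stud. Pure Math. 36 (2002), 153--183.
\bibitem[H]{H} O. Hyodo, A note on $p$-adic \'etale cohomology in the semi-stable reduction case, Invent. Math. 91 (1988), 543--557.
\bibitem[K1]{K1} K. Kato, Logarithmic structures of Fontaine--Illusie, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 191--224.
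\bibitem[K2]{K2} K. Kato, Toric singularities, Amer. J. Math. 116 (1994), 1073--1099.
\bibitem[Ke]{Ke} M. Kerz, Milnor $K$-theory of local rings with finite residue fields, J. Algebraic Geom. 19 (2010), 173--191.
\bibitem[LM]{LM} M. L\"uders, M. Morrow, Milnor $K$-theory of $p$-adic rings, J. Reine Angew. Math. 796 (2023); arXiv:2101.01092.
\bibitem[Mo]{Mo} M. Morrow, $K$-theory and logarithmic Hodge--Witt sheaves of formal schemes in characteristic $p$, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019); arXiv:1512.04703.
\bibitem[N]{N} W. Nizio\l, Toric singularities: log-blow-ups and global resolutions, J. Algebraic Geom. 15 (2006), 1--29.
\bibitem[SS]{SS} S. Saito, K. Sato, On $p$-adic vanishing cycles of log smooth families, Tunisian J. Math. 2 (2020), 309--335; arXiv:1807.11128.
\bibitem[So]{So} C. Soul\'e, $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale, Invent. Math. 55 (1979), 251--295.
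\bibitem[St]{St} The Stacks Project, \texttt{https://stacks.math.columbia.edu}.
\bibitem[Ta]{Ta} J. Tate, Relations between $K_2$ and Galois cohomology, Invent. Math. 36 (1976), 257--274.
\bibitem[Ts]{Ts} T. Tsuji, On $p$-adic nearby cycles of log smooth families, Bull. Soc. Math. France 128 (2000), 529--575.
\bibitem[vdK]{vdK} W. van der Kallen, The $K_2$ of rings with many units, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977), 473--515.
\end{thebibliography}
\end{document}
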